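\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\adeg}{\operatorname{\widehat{\deg}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ex}{ex}

\title{The minimum of the Faltings height of abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G50 (Primary), 11G10, 14G40, 14C20 (Secondary)}
\keywords{Faltings height, abelian surfaces, theta functions, Seshadri constants, the slope method.}

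\begin{document}
\begin{abstract}
We determine the smallest stable Faltings height of an abelian surface over the algebraic numbers. It is twice Deligne's minimum for elliptic curves, and only the square of the elliptic curve with \(j\)-invariant \(0\) attains it. No assumption is made on polarizations or endomorphisms. We also show that the surfaces which are not products of elliptic curves are separated from the minimum by an explicit gap. The proof estimates the leading Taylor coefficients of theta functions of high order, using a classification of the curves of large multiplicity at the origin.
\end{abstract}
\maketitle

\section{Introduction}
We begin by recalling the known lower bounds for the Faltings height.
Let \(A\) be an abelian variety of dimension \(g\) over \(\Qb\). Take a number field \(K\) over which \(A\) has semistable reduction, and let \(\Omega\) be the cotangent module of its N\'eron model along the zero section. The stable Faltings height \cite{Fal} is
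\[
h(A)=\adeg(\det\Omega),\qquad
\|\alpha\|_\sigma^2=\frac{1}{(2\pi)^g}\int_{A_\sigma(\C)}|\alpha\wedge\bar\alpha|
\quad(\sigma\colon K\hookrightarrow\C),
\]
where \(\adeg\) is the Arakelov degree divided by \([K:\Q]\). It satisfies \(h(A\times B)=h(A)+h(B)\).

P. Deligne showed in \cite{Del} that the smallest height of an elliptic curve is
\begin{equation}\label{eq:Deligne}
h_0=-\frac12\log\frac{\varGamma(1/3)^3}{\sqrt3\,\varGamma(2/3)^3}=-0.7487524\ldots,
\end{equation}
attained only by the curve \(E_0\) with \(j\)-invariant \(0\). This value is isolated, by work of S. L\"obrich \cite{Lob} and of J. I. Burgos Gil, R. Menares and J. Rivera-Letelier \cite{BMR}. The latter authors also located the essential minimum near \(-0.748623\), so infinitely many elliptic curves come very close to \(h_0\).

In 1996, J.-B. Bost \cite{Bos1} proved that
\begin{equation}\label{eq:Bost}
h(A)\ge-\frac g2\log2\pi=-g\cdot0.9189\ldots
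\end{equation}
in every dimension; a proof is given in the appendix of \cite{GR}. P. Autissier \cite{Aut} gave lower bounds which also involve the period lattices. Comparing \eqref{eq:Deligne} with \eqref{eq:Bost} raises the problem of finding the true minimum for \(g\ge2\). For \(g=2\), they place the infimum between \(-1.8378\ldots\) and \(2h_0=-1.4975049\ldots\).

For Jacobians of dimension two, the height can be written with Igusa's cusp form of weight ten; see \cite{HP}. J.-B. Bost, J.-F. Mestre and L. Moret-Bailly \cite{BMM} found the value \(-1.4525\ldots\) for \(y^2+y=x^5\), and the Petersson norm of this cusp form is studied numerically in \cite{KKK}. This description requires a principal polarization, and the height is not invariant under isogenies.

In this paper, we solve the problem for \(g=2\). We prove in Theorem \ref{th:main} that
\[
h(A)\ge2h_0
\]
for every abelian surface \(A\) over \(\Qb\), with equality only for \(E_0\times E_0\), and that
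\[
h(A)>-1.497\quad\text{unless \(A\) is a product of two elliptic curves.}
\]
To our knowledge, the minimum was not previously known in any dimension greater than one.

The proof runs as follows. Let \(L\) be a symmetric ample line bundle. By results of Moret-Bailly and Bost, the sections of \(L^n\) form a semistable Hermitian bundle whose slope is bounded below as \(n\to\infty\). We filter it by the order of vanishing at the origin. The leading term of a section is an integral binary form, and Cauchy's inequality bounds its size. Summing over all orders gives a lower bound for \(\adeg\Omega\). This is Bost's slope method \cite{Bos2}, taken to a limit of the kind used for Chebyshev transforms in \cite{WN}. For \(g=1\), it already gives \(h\ge-3/4\).

For \(g=2\), not every binary form occurs as a leading term. Sections of high vanishing order must contain the curves \(C\) with \(C^2<(\operatorname{mult}_0C)^2\), so their leading terms are divisible by powers of the tangent cones. These curves govern Seshadri constants, and they have been studied by A. Steffens \cite{Ste}, by Th.\ Bauer and T. Szemberg \cite{BSz}, and by Th.\ Bauer and M. Schmidt \cite{BSc}. If such a curve is not elliptic, then
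\[
\frac{C^2}{(\operatorname{mult}_0C)^2}=1-\frac1{l^2}
\]
for an odd integer \(l\ge3\). We show that its tangent cone is a stable binary form, and this bounds the loss well enough for \(l\ge5\). If \(l=3\) occurs, then \(A\) is a Jacobian or a particular quotient of a Jacobian by a group of order four. We treat Jacobians by a second estimate, which uses the six Weierstrass directions, and we show that passing to the quotient does not decrease the height.

\section{Curves on an Abelian Surface}\label{sec:curves}
Let \(A\) be an abelian surface over \(\Qb\subset\C\). Let \(\beta\colon\widetilde A\to A\) be the blow-up of the origin, and \(R\) its exceptional curve.

\subsection{Negative curves}
\begin{definition}
For an irreducible curve \(C\subset A\), let \(m_C\) be its multiplicity at the origin and \(\widetilde C\) its strict transform. We set
\[
\kappa_C=m_C^2-C^2=-\widetilde C^2,
\]
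and call \(C\) \emph{negative} if \(\kappa_C>0\). We denote by \(f_C\) a binary form of degree \(m_C\) defining the tangent cone of \(C\) at the origin.
\end{definition}
An elliptic curve through the origin is negative, with \(m_C=\kappa_C=1\). Part (1) of the next lemma is essentially known; see \cite{BSz,BSc}. We include its proof.

\begin{lemma}\label{lem:negative}
Let \(C\) be a negative curve which is not elliptic, and put \(m=m_C\). Then \([-1]C=C\), and the following hold.
\begin{enumerate}
\item There is an odd integer \(l\ge3\) such that \((m,\kappa_C)=(l,1)\) or \((2l,4)\). In the second case, the numerical class of \(\widetilde C\) is divisible by \(2\).
\item If a linear form divides \(f_C\) exactly \(r\) times, then \(2r\le m-\kappa_C\).
\end{enumerate}
\end{lemma}
\begin{proof}
The curves \(C\) and \([-1]C\) have the same numerical class and the same multiplicity at the origin. If they were distinct, we would have \(C^2\ge m^2\). Thus \(C\) is symmetric.

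Write \(A(\C)=\C^2/\Lambda\). Let \((H,\chi)\) be the Appell--Humbert data of \(\mathcal O(C)\), and let \(\vartheta\) be the canonical theta function with divisor \(C\); see \cite{BL}. Then \(\chi\) takes the values \(\pm1\), and
\begin{equation}\label{eq:theta}
\vartheta(-z)=(-1)^m\vartheta(z),\qquad
\vartheta(z+\gamma)=\chi(\gamma)e^{\pi H(z,\gamma)+\pi H(\gamma,\gamma)/2}\vartheta(z)
\quad(\gamma\in\Lambda).
\end{equation}

(1) Let \(m_x\) be the multiplicity of \(C\) at \(x\in A[2]\). The image \(\overline C\) of \(C\) on the Kummer K3 surface is irreducible, and
\(2\overline C^2=C^2-\sum_xm_x^2<0\). Hence \(\overline C^2=-2\), that is,
\[
\kappa_C=4-\sum_{x\ne0}m_x^2 .
\]
So at most three points \(x\ne0\) of \(A[2]\) lie on \(C\), each with multiplicity one.

By \eqref{eq:theta}, we have \((-1)^{m_x}=(-1)^m\chi(\gamma)\) for \(x=\gamma/2\). Since
\(\chi(\gamma+\gamma')=\chi(\gamma)\chi(\gamma')(-1)^{\operatorname{Im}H(\gamma,\gamma')}\), the function \(x\mapsto m_x\bmod2\) is a polynomial of degree at most two on \(A[2]\simeq\mathbb F_2^4\). Such a function is zero, or takes the value \(1\) at four or more points.

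If it is not zero, then \(m\) is odd and \(\kappa_C=1\). If it is zero, then \(m\) is even, \(\kappa_C=4\), and \(\operatorname{Im}H\) is even on \(\Lambda\). In this case the classes of \(C\) and \(\widetilde C\) are divisible by \(2\). The intersection form of \(A\) is even, so \(8\) divides \(C^2=m^2-4\), and \(m/2\) is odd. In both cases \(l=1\) would give \(C^2=0\), and \(C\) would be elliptic.

(2) Take linear coordinates \(x,y\) such that the linear form is \(y\). The restriction of \(\vartheta_x=\partial\vartheta/\partial x\) to \(C\) is a section of \(\mathcal O(C)|_C\). It is not zero, since otherwise \(C\) would be tangent to a constant vector field and hence elliptic. Therefore \(C^2\) is at least the intersection multiplicity \((\vartheta,\vartheta_x)_0\). If \(r=m\), this multiplicity is at least \(m(m+1)\), which is impossible. Thus \(r<m\), and \(\vartheta_x\) has order \(m-1\).

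By the parity of \(\vartheta\), both strict transforms
\[
x^{-m}\vartheta(x,xv),\qquad x^{-(m-1)}\vartheta_x(x,xv)
\]
lie in the ideal \((x^2,v^r)\), whose colength is \(2r\). Noether's formula gives
\(C^2\ge m(m-1)+2r\), which is the assertion.
\end{proof}

We call \(l\) the \emph{level} of \(C\). In both cases of (1), we have \(C^2/m_C^2=1-l^{-2}\).

\begin{proposition}\label{prop:level3}
Suppose that \(A\) contains a negative curve of level \(3\). Then there is a smooth curve of genus two, with Jacobian \(J\), such that \(A\simeq J\) or \(A\simeq J/G\). Here \(G\subset J[2]\) has order four and satisfies \(J[2]=G\oplus G^\perp\) for the Weil pairing.
\end{proposition}
\begin{proof}
Let \(C\) be the curve and \(m=m_C\). Then \((m,C^2)=(3,8)\) or \((6,32)\), and the \(m\) tangent lines are distinct by Lemma \ref{lem:negative} (2). The normalization \(Y\) of \(C\) has genus at most \(1+C^2/2-m(m-1)/2=2\). Since \(C\) is not elliptic, the genus is two.

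The involution of \(Y\) induced by \([-1]\) acts as \(-1\) on holomorphic differentials, so it is the hyperelliptic involution. It preserves each branch at the origin. Hence the points \(w_1,\dots,w_m\in Y\) above the origin are Weierstrass points.

Embed \(Y\) in its Jacobian \(J\) with base point \(w_1\). The map \(Y\to C\) extends to an isogeny \(J\to A\) of degree \(C^2/Y^2=C^2/2\), whose kernel contains all the classes \([w_i-w_j]\). For \(m=6\), these classes generate \(J[2]\). For \(m=3\), they generate a group \(G\) of order four, and the other three Weierstrass points give its orthogonal complement, which meets \(G\) trivially. In each case the group has order \(C^2/2\), so it is the whole kernel.
\end{proof}

\subsection{The Zariski decomposition}
Let \(L\) be an ample line bundle on \(A\). We set
\[
d=L^2/2,\qquad\lambda=\beta^*L/\sqrt d,\qquad
T=\sup\{t\mid\lambda-tR\text{ is big}\}.
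\]
Then \(\lambda^2=2\) and \(T\ge\sqrt2\). We refer to \cite{Laz} for volumes and Zariski decompositions.

\begin{definition}
For \(0\le t\le T\) and a negative curve \(C\), we set
\[
a_C(t)=\frac{\max(0,\,tm_C-\lambda\cdot\widetilde C)}{\kappa_C},\qquad
D(t)=\sum_Cm_Ca_C(t),\qquad b(t)=t-D(t).
\]
\end{definition}

\begin{proposition}\label{prop:Zariski}
For \(0\le t<T\), the negative part of \(\lambda-tR\) is \(\sum_Ca_C(t)\widetilde C\). Only finitely many of the functions \(a_C\) are not identically zero. On \([0,T]\), we have \(b\ge0\) and
\begin{equation}\label{eq:volume}
\vol(\lambda-tR)=2-2\int_0^tb(s)\,ds .
\end{equation}
\end{proposition}
\begin{proof}
Let \(\lambda-tR=P+N\) be the Zariski decomposition. Suppose that \(R\) is a component of \(N\). Then \(P\cdot R=0\), so \(P\) is the pullback of a nef and big class on \(A\), which is ample. It follows that \(N=aR\) with \(a>0\), and \(P\cdot R=t+a>0\), a contradiction. So all components of \(N\) come from negative curves.

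Two distinct components satisfy \((\widetilde C\cdot\widetilde C')^2<\kappa_C\kappa_{C'}\) by negative definiteness. By Lemma \ref{lem:negative} (1), the integer \(\sqrt{\kappa_C\kappa_{C'}}\) divides \(\widetilde C\cdot\widetilde C'\). Hence \(\widetilde C\cdot\widetilde C'=0\). Now \(P\cdot\widetilde C=0\) shows that the coefficient of \(\widetilde C\) is \(a_C(t)\). Conversely, if \(a_C(t)>0\), then \((\lambda-tR)\cdot\widetilde C<0\) and \(\widetilde C\) occurs in \(N\).

The support of \(N\) increases with \(t\), and the number of its components is bounded by the Picard number. This gives the finiteness. Finally, \(b(t)=P\cdot R\ge0\), and
\[
\vol(\lambda-tR)=P^2=2-t^2+\sum_C\kappa_Ca_C(t)^2
\]
has derivative \(-2b(t)\). The case \(t=T\) follows by continuity.
\end{proof}

\section{Hermitian Bundles of Binary Forms}\label{sec:forms}
In this section, \(\Omega\) is any Hermitian vector bundle of rank two over \(\OK\), and \(\mu=\frac12\adeg\Omega\). Submodules and quotients carry the induced metrics. We enlarge \(K\) so that the given forms split into linear factors. The constants in \(O(\cdot)\) are absolute.

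\subsection{Forms with a prescribed factor}
We regard \(S_k=\Sym^k\Omega\) as a module of binary forms on the dual of \(\Omega\). At each \(\sigma\colon K\hookrightarrow\C\), we give it the norm
\[
\|P\|_\sigma^2=\int_{\mathbb S}|P|^2,
\]
where \(\mathbb S\) is the unit sphere of \(\Omega_\sigma^\vee\) with its invariant probability measure. For an orthonormal basis \(x,y\) of \(\Omega_\sigma\), the monomials are orthogonal, and
\begin{equation}\label{eq:monomial}
\|x^uy^{k-u}\|_\sigma^{-2}=(k+1)\binom ku,\qquad\int_{\mathbb S}\log|x|^2=-1 .
\end{equation}
Put \(\eta(s)=-s\log s-(1-s)\log(1-s)\). Since \(\log\binom ku=k\eta(u/k)+O(\log(k+2))\) and \(\int_0^1\eta=1/2\), we have
\begin{equation}\label{eq:degSk}
\adeg S_k=(k+1)\Big(k\mu+\frac k4+O(\log(k+2))\Big).
\end{equation}

\begin{definition}
The \emph{excess} of a saturated submodule \(W\subset S_k\) is
\[
\ex(W)=\adeg W-k\Big(\mu+\frac14\Big)\rk W .
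\]
For a saturated submodule \(\ell\subset\Omega\) of rank one, we set \(\delta(\ell)=\mu-\adeg\ell\). Let \(F\ne0\) be a form of degree \(r\), whose linear factors span \(\ell_1,\dots,\ell_r\), counted with multiplicity. We set \(\delta(F)=\sum_j\delta(\ell_j)\), and we denote by \(W(F,k)\) the saturated submodule of \(S_k\) consisting of the forms divisible by \(F\) over \(K\).
\end{definition}

\begin{lemma}\label{lem:stable}
If no linear form divides \(F\) more than \(r/2\) times, then \(\delta(F)\ge0\).
\end{lemma}
\begin{proof}
For \(\ell\ne\ell'\), the map \(\ell\otimes\ell'\to\det\Omega\) is injective and has norm at most one. Thus \(\delta(\ell)+\delta(\ell')\ge0\). If a factor \(\ell\) of multiplicity \(q\) has \(\delta(\ell)<0\), then \(\delta(F)\ge(2q-r)\delta(\ell)\ge0\).
\end{proof}

\begin{proposition}\label{prop:first}
For a form \(F\ne0\) of degree \(r\) and \(W=W(F,k)\), we have
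\[
\ex(W)\le\Big(\frac r4-\delta(F)+O(\log(k+2))\Big)\rk W .
\]
\end{proposition}
\begin{proof}
We may assume that \(q=k-r\ge0\). By Gauss's lemma, multiplication is an isomorphism of \(\OK\)-modules
\(\ell_1\otimes\dots\otimes\ell_r\otimes S_q\to W\).

Fix \(\sigma\), and scale \(F\) so that it is a product of linear forms of length one in \(\Omega_\sigma\). Take an orthonormal basis \(p_0,\dots,p_q\) of \(S_{q,\sigma}\) such that the \(Fp_i\) are orthogonal. By unitary invariance, \(\sum_i|p_i|^2=q+1\) on \(\mathbb S\). Jensen's inequality and \eqref{eq:monomial} give
\[
\sum_i\log\|Fp_i\|_\sigma^2\ge\sum_i\int_{\mathbb S}|p_i|^2\log|F|^2=-(q+1)r .
\]
Hence
\[
\adeg W\le\adeg S_q+(q+1)\Big(r\mu-\delta(F)+\frac r2\Big),
\]
and the assertion follows from \eqref{eq:degSk}.
\end{proof}

\subsection{Powers of a sextic}
Proposition \ref{prop:first} is strong when \(\delta(F)\) is large. The next estimate is strong when it is small.

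\begin{proposition}\label{prop:second}
Let \(f\) be a squarefree form of degree six, and put \(\delta=\delta(f)/6\). If \(u\ge0\) and \(k-6u\ge5\), then
\[
\ex(W(f^u,k))-\ex(W(f^{u+1},k))\le
6\Big(\frac k2\,\eta\Big(\frac uk\Big)-\frac k4+(k-2u)\delta\Big)+O(\log k).
\]
\end{proposition}
\begin{proof}
Taking the term of order \(u\) at each root of \(f\) defines an injection
\[
W(f^u,k)/W(f^{u+1},k)\longrightarrow
\bigoplus_{j=1}^6\ell_j^{\otimes u}\otimes(\Omega/\ell_j)^{\otimes(k-u)}
\]
of \(\OK\)-modules of rank six. The \(j\)-th summand has degree \(k\mu+(k-2u)\delta(\ell_j)\). By \eqref{eq:monomial}, the square of the norm of this map is at most \(6(k+1)\binom ku\) at each \(\sigma\). Taking determinants gives the inequality.
\end{proof}

\section{Leading Terms of Theta Functions}\label{sec:jets}
\subsection{The integral structure}
We use the following result of Moret-Bailly \cite{MB1,MB2} and Bost; see \cite[\S4]{Bos2} and \cite[\S4]{Bos3}.

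\begin{theorem}\label{th:MB}
Let \(M\) be a symmetric ample line bundle on an abelian surface \(A\) over \(\Qb\). Over a sufficiently large number field \(K\), there are a semi-abelian model \(\mathcal A\) of \(A\) over \(\OK\) and a Hermitian line bundle \(\mathcal M\) on \(\mathcal A\) extending \(M\), with the following properties.
\begin{enumerate}
\item The curvature forms of \(\mathcal M\) are translation invariant, and its restriction to the zero section is isometrically trivial.
\item The module \(H^0(\mathcal A,\mathcal M)\) is a lattice in \(H^0(A_K,M)\). With the \(L^2\)-norms for the Haar probability measures, it is semistable of slope
\[
-\frac12h(A)+\frac14\log\frac{h^0(A,M)}{(2\pi)^2}.
\]
\end{enumerate}
\end{theorem}

Fix a symmetric ample line bundle \(L\) on \(A\), and keep the notation of Section \ref{sec:curves}. Let \(\Omega\) be the cotangent module of \(\mathcal A\) along the zero section. Up to base change, it does not depend on the model. We give \(\Omega_\sigma\) the metric dual to the Riemann form \(H_\sigma\) of \(L\).

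The torus \(A_\sigma(\C)\) has volume \(d\) for \(H_\sigma\). So, in unitary coordinates, the square of the Faltings norm of \(dz_1\wedge dz_2\) is \(4d/(2\pi)^2\). Therefore
\begin{equation}\label{eq:mu}
\mu=\frac12h(A)+\frac14\log d-\frac12\log\pi .
\end{equation}

\subsection{The fundamental inequality}
\begin{definition}
Let \(0<\tau\le T\). For \(n\ge1\), put \(\nu=n\sqrt d\). For each integer \(0\le k<\tau\nu\), we set
\[
F_k=\prod_Cf_C^{\lceil\nu a_C(k/\nu)\rceil},\qquad W_k=W(F_k,k),
\]
where \(C\) runs over the negative curves. We define
\[
\Xi(\tau)=\liminf_{n\to\infty}\ \nu^{-3}\sum_{0\le k<\tau\nu}\ex(W_k).
\]
\end{definition}
From now on, implied constants may depend on \(A\) and \(L\), but not on \(n\) or \(k\). We have
\begin{equation}\label{eq:rank}
\deg F_k=\nu D(k/\nu)+O(1),\qquad\rk W_k=\nu b(k/\nu)+O(1).
\end{equation}

\begin{theorem}\label{th:fundamental}
Put \(c=\frac12h(A)+\frac34\). For \(0<\tau\le T\), we have
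\[
\int_0^\tau b(t)\,t\Big(c-\frac12\log t\Big)dt+\Xi(\tau)\ge0 .
\]
\end{theorem}
\begin{proof}
Apply Theorem \ref{th:MB} to \(M=L^n\). Let \(\mathcal V_k\) be the submodule of \(H^0(\mathcal A,\mathcal M)\) of sections vanishing to order at least \(k\) at the origin, and put \(k_0=\lceil\tau\nu\rceil\). The rank of \(\mathcal V_0\) is \(\nu^2\), so semistability gives
\begin{equation}\label{eq:lower}
\sum_{k<k_0}\adeg(\mathcal V_k/\mathcal V_{k+1})=\adeg(\mathcal V_0/\mathcal V_{k_0})\ge-O(\nu^2).
\end{equation}
Since \(\mathcal A\) is smooth and \(\mathcal M\) is trivial along the zero section, the term of degree \(k\) defines an injection \(\mathcal V_k/\mathcal V_{k+1}\to S_k\) of \(\OK\)-modules. Let \(U_k\) be the saturation of its image.

We first bound the norm of this injection. At \(\sigma\), a section \(s\) is given by a theta function \(\vartheta\) with
\(\|s(z)\|^2=|\vartheta(z)|^2e^{-\pi nH_\sigma(z,z)}\). The mean value inequality on balls of radius \(n^{-1/2}\) gives \(\sup\|s\|\le O(n)\|s\|_{L^2}\). This is uniform in \(\sigma\), because \((A,L)\) has finitely many conjugates. If \(P\) is the term of degree \(k\) of \(\vartheta\), then for every \(\rho>0\),
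\[
\rho^{2k}\|P\|_\sigma^2\le\int_{\mathbb S}|\vartheta(\rho z)|^2\le e^{\pi n\rho^2}\sup\|s\|^2 .
\]
Choosing \(\rho^2=k/(\pi n)\), we obtain
\begin{equation}\label{eq:upper}
\adeg(\mathcal V_k/\mathcal V_{k+1})\le\adeg U_k+
\Big(\frac k2\log\frac{\pi en}k+O(\log(n+1))\Big)\rk U_k,
\end{equation}
where the first term in parentheses is zero for \(k=0\).

We next replace \(U_k\) by \(W_k\). A nonzero section in \(\mathcal V_k\) defines an effective divisor of class \(\nu\lambda-kR\) on \(\widetilde A\). If \(a_C(k/\nu)>0\), its intersection number with \(\widetilde C\) is \(-\nu\kappa_Ca_C(k/\nu)\). So it contains \(\widetilde C\) at least \(\nu a_C(k/\nu)\) times. Hence \(U_k\subset W_k\). By \eqref{eq:volume} and the continuity of the volume,
\[
\sum_{k<k_0}\rk U_k=\nu^2-\frac{\nu^2}2\vol(\lambda-\tau R)+o(\nu^2)
=\nu^2\int_0^\tau b(t)\,dt+o(\nu^2).
\]
Together with \eqref{eq:rank}, this gives
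\begin{equation}\label{eq:corank}
\sum_{k<k_0}\rk(W_k/U_k)=o(\nu^2).
\end{equation}

Choose the \(f_C\) integral, and choose independent elements \(x,y\in\Omega\), all over a fixed number field. The elements \(F_kx^iy^j\) of degree \(k\) lie in \(W_k\), span it over \(K\), and have norms at most \(e^{O(\nu)}\). Some of them give a \(K\)-basis of \((W_k/U_k)\otimes K\). Hadamard's inequality then shows that
\begin{equation}\label{eq:UW}
\adeg U_k=\adeg W_k-\adeg(W_k/U_k)\le\adeg W_k+O(\nu)\rk(W_k/U_k).
\end{equation}

Combining \eqref{eq:lower}--\eqref{eq:UW}, we have
\[
0\le\sum_{k<k_0}\Big\{\ex(W_k)+k\Big(\mu+\frac14+\frac12\log\frac{\pi en}k\Big)\rk W_k\Big\}+o(\nu^3).
\]
By \eqref{eq:mu}, the expression in the inner parentheses equals \(c-\frac12\log(k/\nu)\). We divide by \(\nu^3\), use \eqref{eq:rank}, and let \(n\to\infty\).
\end{proof}

\begin{remark}
For an elliptic curve \(E\), the same computation reads
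\(\int_0^1t\big(h(E)+\frac12-\frac12\log t\big)dt\ge0\), that is, \(h(E)\ge-3/4\). This differs from \eqref{eq:Deligne} by less than \(0.0013\).
\end{remark}

\section{Estimates of the Height}\label{sec:estimates}
The inequality \(h(A)>-1.497\) is equivalent to \(c>0.0015\). We prove it for three classes of surfaces.

\subsection{Jacobians}
\begin{proposition}\label{prop:Jacobian}
The Jacobian \(J\) of a smooth curve \(Y\) of genus two over \(\Qb\) satisfies \(h(J)>-1.497\).
\end{proposition}
\begin{proof}
Embed \(Y\) in \(J\) by means of a Weierstrass point, and take \(L=\mathcal O(Y)\), so that \(d=1\). As in \cite{Ste}, consider \(C=[2]Y\). The map \(Y\to C\) is an immersion. It is injective, except that it sends the six Weierstrass points to the origin, where the tangent directions are their distinct canonical images. Thus \(f=f_C\) is a squarefree sextic, and \(\widetilde C\equiv4\lambda-6R\).

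The class \(\lambda-\frac43R\equiv\frac14\widetilde C+\frac16R\) is nef, since it has degree \(0\) on \(\widetilde C\) and positive degree on \(R\). For \(\frac43\le t\le\frac32\), we therefore have the Zariski decomposition
\[
\lambda-tR\equiv(9-6t)\Big(\lambda-\frac43R\Big)+\frac{3t-4}2\,\widetilde C .
\]
So \(T=\frac32\). We have \(D=0\) on \([0,\frac43]\), while \(D(t)=9t-12\) and \(b(t)=12-8t\) on \([\frac43,\frac32]\). Integration gives
\begin{gather*}
\int_0^Tb(t)\,t\,dt=\frac{17}{18},\qquad\int_0^Tb(t)D(t)\,dt=\frac1{18},\\
\int_0^Tb(t)\,t\log t\,dt=\frac92\log\frac32-\frac{32}9\log\frac43-\frac{85}{108}=0.014686\ldots.
\end{gather*}

Put \(\delta=\delta(f)/6\). We bound \(\Xi=\Xi(\frac32)\) in two ways. Since \(\delta(F_k)=\delta\deg F_k\), Proposition \ref{prop:first} gives
\begin{equation}\label{eq:Xi1}
\Xi\le\frac1{18}\Big(\frac14-\delta\Big).
\end{equation}

For the second bound, the terms with \(k\le\frac43\nu\) contribute nothing to \(\Xi\), by \eqref{eq:degSk}. For the other terms, we filter \(W_k\) by the modules \(W(f^u,k)\) and apply Proposition \ref{prop:second}. The last module has rank at most five, and its excess is at most \(O(\nu)\) by Proposition \ref{prop:first}. Hence
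\[
\Xi\le6\iint_\Delta\Big(\frac t2\,\eta\Big(\frac ut\Big)-\frac t4+(t-2u)\delta\Big)du\,dt,
\]
where \(\Delta\) is given by \(\frac43\le t\le\frac32\) and \(\frac{3t-4}2\le u\le\frac t6\). This is the triangle with vertices \((\frac43,0)\), \((\frac43,\frac29)\), \((\frac32,\frac14)\). It has area \(\frac1{54}\) and centroid \((\frac{25}{18},\frac{17}{108})\). The integrand is concave in \((t,u)\), so its mean is at most its value at the centroid. We obtain
\begin{equation}\label{eq:Xi2}
\Xi\le\frac19\Big(\frac{25}{36}\,\eta\Big(\frac{17}{150}\Big)-\frac{25}{72}+\frac{29}{27}\,\delta\Big),
\qquad\eta\Big(\frac{17}{150}\Big)<0.3535 .
\end{equation}

We use \eqref{eq:Xi1} if \(\delta\ge0.144\), and \eqref{eq:Xi2} otherwise. In both cases \(\Xi<0.0059\). Theorem \ref{th:fundamental} now gives
\[
c\ge\frac{18}{17}\,(0.007343-0.0059)>0.0015 .\qedhere
\]
\end{proof}

\subsection{Quotients of Jacobians}
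The next inequality is due to G. R\'emond \cite{Rem}. We give a short proof.

\begin{lemma}\label{lem:additive}
For an abelian subvariety \(B\) of an abelian variety \(A\) over \(\Qb\), we have \(h(A)\ge h(B)+h(A/B)\).
\end{lemma}
\begin{proof}
Take a complementary abelian subvariety \(B'\), and put \(G=B\cap B'\). Then \(A\simeq(B\times B')/G\) and \(A/B\simeq B'/G\). Work over a field \(K\) of semistable reduction. The two isogenies extend to the connected N\'eron models, with quasi-finite flat kernels \(\mathcal G\) and \(\mathcal G'\). Let \(\omega_{\mathcal G}\) and \(\omega_{\mathcal G'}\) be their cotangent modules at the identity. Faltings's isogeny formula \cite[Lemma 5]{Fal} gives
\begin{align*}
h(A)&=h(B)+h(B')+\tfrac12\log|G|-[K:\Q]^{-1}\log|\omega_{\mathcal G}|,\\
h(A/B)&=h(B')+\tfrac12\log|G|-[K:\Q]^{-1}\log|\omega_{\mathcal G'}| .
\end{align*}
At each finite place, these modules depend only on the finite parts of the kernels. The second projection induces a homomorphism between the finite parts which is injective on generic fibers. The length of the cotangent module of a finite flat commutative group scheme does not decrease under such a homomorphism \cite[\S3]{Far}. Hence \(|\omega_{\mathcal G}|\le|\omega_{\mathcal G'}|\).
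\end{proof}

\begin{proposition}\label{prop:quotient}
If \(A\) contains a negative curve of level \(3\), then \(h(A)>-1.497\).
\end{proposition}
\begin{proof}
By Propositions \ref{prop:level3} and \ref{prop:Jacobian}, it is enough to show that \(h(J/G)\ge h(J)\) when \(J[2]=G\oplus G^\perp\). The maps \(x\mapsto(x,x)\) and \((x,y)\mapsto2x-2y\) give an exact sequence
\[
0\longrightarrow J\longrightarrow J/G\times J/G^\perp\longrightarrow J\longrightarrow0 .
\]
Lemma \ref{lem:additive} gives \(h(J/G)+h(J/G^\perp)\ge2h(J)\). The surfaces \(J/G\) and \(J/G^\perp\) are dual to each other, and dual abelian varieties have the same height by a theorem of Raynaud \cite{Ray}.
\end{proof}

\subsection{The remaining surfaces}
\begin{proposition}\label{prop:general}
Suppose that \(A\) is not a product of two elliptic curves, and that it contains no negative curve of level \(3\). Then \(h(A)>-1.497\).
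\end{proposition}
\begin{proof}
We first choose \(L\). If \(A\) is simple, take any symmetric ample line bundle. Otherwise, choose distinct elliptic curves \(E,E'\) through the origin with \(E\cdot E'\) minimal, and take \(L=\mathcal O(E+E')\). Then \(d=E\cdot E'\ge2\), since \(A\) is not a product. By minimality, every elliptic curve \(C\) through the origin satisfies \(L\cdot C\ge d\), and hence \(\lambda\cdot\widetilde C\ge\sqrt2\).

It follows that \(a_C=0\) on \([0,\sqrt2]\) for elliptic \(C\). Every other negative curve has \(\delta(f_C)\ge0\), by Lemmas \ref{lem:negative} (2) and \ref{lem:stable}. Thus Proposition \ref{prop:first} gives
\(\Xi(\sqrt2)\le\frac14\int_0^{\sqrt2}bD\,dt\).

Suppose that \(c\le0.0015\). Put \(\varphi(t)=0.0015\,t-\frac12t\log t\), and define
\[
I(Z)=\int_0^{\sqrt2}\big(t-Z(t)\big)\Big(\varphi(t)+\frac{Z(t)}4\Big)dt
\]
for a continuous function \(Z\). Since \(b\ge0\), Theorem \ref{th:fundamental} implies that \(I(D)\ge0\). We derive a contradiction by comparing \(D\) with
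\[
D_0(t)=25\max(0,t-\varepsilon),\qquad\varepsilon=\sqrt{48/25}.
\]

Every irreducible curve \(C\) which is not elliptic satisfies \(C^2\ge\frac{24}{25}m_C^2\), because all levels are at least \(5\). The Hodge index theorem gives \(\lambda\cdot\widetilde C\ge\varepsilon m_C\). Hence \(\lambda-\varepsilon R\) is nef, and \(D=0\) on \([0,\varepsilon]\).

For \(\varepsilon\le t<\sqrt2\), let \(P\) be the positive part of \(\lambda-tR\). Then \(0\le P\cdot(\lambda-\varepsilon R)\le2-\varepsilon t\). By \eqref{eq:volume} and the Hodge index theorem,
\[
2-t^2+2\int_\varepsilon^tD(s)\,ds=P^2\le\frac{(2-\varepsilon t)^2}{2-\varepsilon^2}=2-t^2+25(t-\varepsilon)^2 .
\]
In other words, \(Q(t)=\int_\varepsilon^t(D-D_0)\,ds\le0\) on \([\varepsilon,\sqrt2]\).

Put \(w=t/4-\varphi-D_0/2\). On this interval, we have \(w'<0\) and \(w(\sqrt2)=0.239\ldots>0\). The integrand of \(I\) is concave in \(Z\), and its derivative at \(D_0\) is \(w\). Therefore
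\[
I(D)-I(D_0)\le\int_\varepsilon^{\sqrt2}(D-D_0)\,w\,dt
=Q(\sqrt2)\,w(\sqrt2)-\int_\varepsilon^{\sqrt2}Q\,w'\,dt\le0 .
\]

It remains to evaluate \(I(D_0)\). Elementary integration over \([0,\sqrt2]\) gives
\begin{gather*}
\int(t-D_0)\,t\,dt=0.92847\ldots,\qquad
\int(t-D_0)\,t\log t\,dt=0.007611\ldots,\\
\int(t-D_0)\,D_0\,dt=0.009475\ldots.
\end{gather*}
Hence
\[
I(D)\le I(D_0)<0.0015\cdot0.93-\frac{0.00761}2+\frac{0.00948}4=-0.00004,
\]
which contradicts \(I(D)\ge0\).
\end{proof}

\section{Main Result}\label{sec:main}
\subsection{The minimum in dimension two}
\begin{theorem}\label{th:main}
Let \(A\) be an abelian surface over \(\Qb\).
\begin{enumerate}
\item If \(A\) is not isomorphic to a product of two elliptic curves, then \(h(A)>-1.497\).
\item We have
\[
h(A)\ge2h_0=-\log\frac{\varGamma(1/3)^3}{\sqrt3\,\varGamma(2/3)^3}=-1.4975049\ldots,
\]
with equality if and only if \(A\simeq E_0\times E_0\).
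\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) follows from Propositions \ref{prop:quotient} and \ref{prop:general}. Since \(-1.497>2h_0\), only products remain in (2). For these, we apply \(h(E\times E')=h(E)+h(E')\) and Deligne's theorem \eqref{eq:Deligne}.
\end{proof}

\subsection{Consequences}
\begin{corollary}
The value \(2h_0\) is isolated in the set of heights of abelian surfaces over \(\Qb\). On the moduli space of principally polarized abelian surfaces, every point of height at most \(-1.497\) lies on the divisor of polarized products.
\end{corollary}
\begin{proof}
The first assertion follows from Theorem \ref{th:main} (1), because \(h_0\) is isolated among the heights of elliptic curves \cite{Lob,BMR}. The second follows from Proposition \ref{prop:Jacobian}, because every point outside this divisor is a Jacobian.
\end{proof}

\begin{corollary}\label{cor:higher}
Let \(A\) be an abelian variety of dimension \(g\) over \(\Qb\) whose simple isogeny factors have dimension at most two. Then \(h(A)\ge gh_0\), and \(E_0^g\) attains this bound.
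\end{corollary}
\begin{proof}
Take a simple abelian subvariety \(B\ne0\). We have \(h(B)\ge h_0\dim B\) by \eqref{eq:Deligne} or Theorem \ref{th:main}. Now apply Lemma \ref{lem:additive} and induction on \(g\).
\end{proof}

\begin{remark}
We do not claim that the constant \(-1.497\) is optimal. We also leave open whether \(h(A)\ge gh_0\) holds in every dimension. By the proof of Corollary \ref{cor:higher}, a counterexample of least dimension would be simple and would have dimension at least three.
\end{remark}

\end{document}
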